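\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\MPC}{$\mathsf{MPC}$}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\bit}{\operatorname{bit}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}.}

\begin{document}
\title{One Expander versus Two in the Massively Parallel Computation Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study connectivity of well-connected graphs in the Massively Parallel Computation model, with $n^\delta$ memory per machine. Assadi, Sun, and Weinstein showed that $O(\log\log n)$ rounds suffice when every component is an expander. Whether a constant number of rounds suffices was left open.

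We prove that $\Omega(\log\log n)$ rounds are necessary, assuming the 2-cycle conjecture. The bound applies to arbitrary algorithms with polynomially many machines, and already to distinguishing one $6$-regular expander from two.

This follows from a general theorem. Under the same conjecture, no algorithm with $o(\log r)$ rounds can distinguish \emph{any} two regular graphs that have the same size, the same degree, and girth at least $r$, even with inverse polynomial advantage. We also obtain tight bounds for testing bipartiteness and for finding the components of a union of two random regular graphs.
\end{abstract}

\section{Introduction.}

\subsection{Counting Rounds: the \MPC{} model.}\label{sec:model}

The Massively Parallel Computation (\MPC) model \cite{KSV} describes a cluster in which no machine can hold the whole input. Each machine has a local memory of $S$ words of $O(\log n)$ bits. In a round, it computes on its own data and then sends and receives at most $S$ words. The cost of an algorithm is its number of rounds.

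For graphs on $n$ vertices we take $S=n^\delta$ and allow $n^c$ machines, where $\delta\in(0,1)$ and $c\ge1$ are arbitrary constants. Hidden constants may depend on both. The input is the sorted list of edges, split evenly among the machines. Algorithms may be randomized. As in the lower bound framework of \cite{RVW}, local computation is unrestricted and non-uniform: a machine may apply any function, and this function may depend on $n$.

With polynomially many machines, several basic operations on polynomially many words take $O(1)$ rounds. We can copy a word to many machines, or add many numbers, along a tree of fan-out $n^{\delta/2}$. By comparing all pairs of items, we can then sort, look up table entries, and invert permutations. We can also compute the load of every machine before a round is executed, and reject if a limit would be exceeded. At the cost of a constant factor, we may therefore assume that an algorithm for a promise problem respects its bounds on all inputs.

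A superconstant lower bound in this model for a problem in $\mathsf P$ would separate $\mathsf{NC}^1$ from $\mathsf P$ \cite{RVW}. For this reason, lower bounds are usually based on the following conjecture \cite{RVW,YV,BDELM,GKU,NS,CC}. In the \emph{2-cycle problem}, the input is either one cycle of length $M$ or two cycles of length $M/2$, and the task is to decide which.

\begin{conjecture}[2-cycle conjecture]\label{conj}
For all $\delta\in(0,1)$ and $c\ge1$ there is $\kappa>0$ such that the following holds for all sufficiently large even $M$. Every algorithm with local memory $M^\delta$ and $M^c$ machines that solves the 2-cycle problem with error at most $1/M$ takes at least $\kappa\log M$ rounds.
\end{conjecture}

\subsection{Well-Connected Graphs and the Motivation for a Lower Bound.}

Cycles are very poorly connected, so one can hope for faster algorithms on graphs that are well connected. The usual measure is the \emph{spectral gap}. For a connected $\Delta$-regular graph it equals $1-\mu/\Delta$, where $\mu$ is the second largest eigenvalue of the adjacency matrix. We write $\lambda$ for the smallest gap of a component of the input. Graphs whose gap is bounded below by a positive constant are \emph{expanders}.

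\paragraph{Results related to upper bounds}
Assadi, Sun, and Weinstein \cite{ASW} find connected components in $O(\log\log n+\log(1/\lambda))$ rounds. For components of diameter $D$, Behnezhad et al.\ \cite{BDELM}, improving on Andoni et al.\ \cite{ASSWZ}, obtain $O(\log D+\log\log n)$ rounds, and Coy and Czumaj \cite{CC} do so deterministically. Farhadi, Liu, and Shi \cite{FLS} achieve the bound of \cite{ASW} on a PRAM with linear work. {\L}\k{a}cki et al.\ \cite{LMOS} use random walks to test bipartiteness in $O(\log\log n)$ rounds, for any constant distance parameter.

\paragraph{Results related to lower bounds}
Assadi, Sun, and Weinstein prove that deciding connectivity of sparse graphs with constant $\lambda$ takes $\Omega(\log_S n)$ rounds. This bound is unconditional, but it is only a constant when $S=n^\delta$. Conjecture~\ref{conj} implies lower bounds of $\Omega(\log D)$ \cite{BDELM,CC} and, on a PRAM and for $\lambda$ below an inverse polylogarithm of $n$, of $\Omega(\log(1/\lambda))$ \cite{FLS}. The hard inputs in these results have vanishing spectral gap, so they give no bound for expanders.

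\paragraph{The remaining question}
On bounded-degree expanders, none of the algorithms above goes below $\log\log n$ rounds, while the lower bounds allow a constant. We close this gap under Conjecture~\ref{conj}; see Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}\hline
Problem & Upper bound & Our lower bound\\\hline
Deciding connectivity, constant spectral gap & $O(\log\log n)$ \cite{ASW} & $\Omega(\log\log n)$\\\hline
Testing bipartiteness & $O(\log\log n)$ \cite{LMOS} & $\Omega(\log\log n)$\\\hline
Components of two random regular graphs & $O(\log\log n)$ \cite{ASW} & $\Omega(\log\log n)$\\\hline
\end{tabular}
\caption{Rounds on bounded-degree graphs. The lower bounds assume Conjecture~\ref{conj}.}\label{tab}
\end{table}

\subsection{Our Results.}

For an algorithm $A$ and a graph $G$ on $[n]$, let $\acc_A(G)$ be the probability that $A$ accepts $G$ after the names of the vertices have been permuted uniformly at random. It depends only on the isomorphism type of $G$. The \emph{advantage} of $A$ on a pair of graphs $G_0,G_1$ is $|\acc_A(G_0)-\acc_A(G_1)|$. If $A$ decides, with error at most $1/3$, a graph property that exactly one of the two graphs has, then its advantage is at least $1/3$.

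\paragraph{Regular graphs of large girth}
Our main result does not refer to any particular problem.

\begin{theorem}\label{thm:main}
Assume Conjecture~\ref{conj}. For all $\delta\in(0,1)$ and $c\ge1$ there are $\kappa>0$ and $r_0$ such that the following holds. Let $\Delta\ge3$, and let $G_0,G_1$ be $\Delta$-regular graphs on $n$ vertices, both of girth at least $r\ge r_0$. Then every algorithm with local memory $n^\delta$, $n^c$ machines, and at most $\kappa\log r$ rounds has advantage less than $n^{-c}$ on $G_0,G_1$.
\end{theorem}

\paragraph{Connectivity of expanders}
Applying the theorem to Ramanujan graphs shows that $\Omega(\log\log n)$ rounds are needed to tell one $6$-regular graph of spectral gap at least $1/4$ from a disjoint union of two such graphs (Corollary~\ref{cor:exp}). Hence the round bound of \cite{ASW} is optimal whenever $1/\operatorname{polylog}n\le\lambda\le1/4$. A step of a PRAM with polynomially many processors can be simulated in $O(1)$ rounds, so the same is true of the time bound of \cite{FLS}.

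\paragraph{Testing, approximation, and random inputs}
The same lower bound holds for testing bipartiteness and for several approximation problems on bounded-degree graphs (Corollary~\ref{cor:apx}). It also holds on average, for finding the components of a union of two uniformly random regular graphs (Corollary~\ref{cor:rand}).

\paragraph{The approach}
A direct reduction would have to turn a long cycle into an expander, which seems as hard as the 2-cycle problem itself. Instead, we run the algorithm on inputs that violate its promise. In Section~\ref{sec:swaps} we transform $G_0$ into $G_1$ by polynomially many \emph{swaps}, each of which exchanges the ends of two edges and keeps the girth large. An algorithm that distinguishes $G_0$ from $G_1$ has inverse polynomial advantage on one of these swaps.

In Section~\ref{sec:reduction} we rewire many tree-shaped neighborhoods of the graph according to $\Omega(r)$ given permutations. Up to isomorphism, the rewiring either performs that swap or does nothing, depending on one bit of the product of the permutations. Many parallel runs of the algorithm then reveal the whole product. Finally, $O(\log n/\log r)$ such products solve the 2-cycle problem.

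\begin{remark}\rm
The reduction is unconditional, but it is non-uniform and uses polynomially many machines. We therefore need Conjecture~\ref{conj} for the model of Section~\ref{sec:model}. Our bounded-degree instances have diameter $\Omega(\log n)$, so they do not show that the second term of $O(\log D+\log\log n)$ is needed for smaller $D$.
\end{remark}

\subsection{Comparison with Other Results.}

The closest work in \MPC{} is that of Ghaffari, Kuhn, and Uitto \cite{GKU}, refined by Czumaj, Davies, and Parter \cite{CDP}. They derive conditional lower bounds from lower bounds in the $\mathsf{LOCAL}$ model by laying out the distance layers of a neighborhood along the paths of the input. Their results apply to \emph{component-stable} algorithms, whose output at a vertex does not depend on the other components. An algorithm that decides connectivity cannot be of this kind, and we make no such assumption.

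The idea of exchanging edges between corresponding layers of isomorphic neighborhoods comes from finite model theory \cite{GS,AMSS}. In particular, Anderson et al.\ \cite{AMSS} use two neighborhoods to encode the parity of a string. Parity is easy in \MPC, so we use polynomially many neighborhoods, and arrange that the rewiring has no effect on all but two of them. The passage to a single swap is the hybrid argument \cite{GM}. Rewiring through distant edges to preserve girth goes back to Erd\H{o}s and Sachs \cite{ES}. Iterating a fast routine for short paths in order to handle long cycles is also the last step in \cite{BDELM,GKU,CC}.

\section{The Role of Girth.}

Two observations show what can be expected of Theorem~\ref{thm:main}. Neither is used in the proofs.

First, the bound $\Omega(\log r)$ cannot be improved in general. Suppose that $G_0$ has girth exactly $r$ and $G_1$ has larger girth. Only $G_0$ has a closed non-backtracking walk of length $r$. Such a walk can be detected by repeated squaring of the Boolean non-backtracking matrix, which takes $O(\log r)$ rounds with polynomially many machines.

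Second, a few short cycles can already reveal the number of components. For fixed $\Delta\ge3$ and $\ell\ge3$, the number of $\ell$-cycles in a random $\Delta$-regular graph is asymptotically Poisson with mean $(\Delta-1)^\ell/(2\ell)$ \cite{W}. In a union of two such graphs the mean doubles. For a large constant $\ell$, counting these cycles distinguishes the two distributions in $O(1)$ rounds with probability $0.99$. This is why our result for random graphs concerns finding the components rather than counting them.

\section{Swaps in Regular Graphs of Large Girth.}\label{sec:swaps}

In this section and the next, we set $\gamma=(1-\delta)/3$ and fix integers $\Delta\ge3$ and $g\ge20$ such that
\[
B:=(2\Delta)^g\le n^\gamma\le n^{1/3}.
\]
We assume that $n$ is sufficiently large in terms of $\delta$ and $c$. Let
\[
k=\lfloor(g-3)/4\rfloor\ge4,\qquad h=2k+1,\qquad\text{so that }2h+1\le g.
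\]
In a graph of maximum degree at most $\Delta$, a ball of radius $g$ has at most $2\Delta^g\le B$ vertices. The distance between two edges or sets is the smallest distance between their vertices. A cycle is \emph{short} if its length is at most $g$. A graph is \emph{good} if it is a simple $\Delta$-regular graph on $[n]$ with no short cycle.

\paragraph{Description}
A \emph{branch} of a graph $H$ is a rooted subtree of depth $h$ in which every vertex of depth less than $h$ has exactly $\Delta-1$ children and has no edges in $H$ other than its tree edges. The leaves may have further edges.

Let $G$ be a simple $\Delta$-regular graph with edges $xu$ and $yv$, where $x\ne y$. Suppose that in $G-\{xu,yv\}$ the vertices $u$ and $v$ are the roots of two vertex-disjoint branches that contain neither $x$ nor $y$. A \emph{swap} replaces $xu,yv$ by $xv,yu$. The result is again simple and $\Delta$-regular, and the reverse operation is also a swap.

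\begin{theorem}\label{thm:swaps}
For any good graphs $G_0$ and $G_1$, there is a sequence of at most $n^3$ swaps that transforms $G_0$ into a graph isomorphic to $G_1$ and passes only through good graphs.
\end{theorem}

We prove the theorem in Section~\ref{sec:global}, after treating graphs that differ in few edges.

\subsection{Scattered edges and completions.}

Edges are \emph{scattered with respect to} a vertex set $X$ if they are at distance at least $g$ from each other and from $X$.

\begin{fact}\label{fact}
Let $F$ be a simple graph of maximum degree at most $\Delta$. Let $X$ be a vertex set that contains every vertex of degree less than $\Delta$ and meets every short cycle.
\begin{enumerate}
\item If $(|X|+2t)B<|V(F)|$, then $F$ has $t$ edges scattered with respect to $X$.
\item If we delete any $t$ edges scattered with respect to $X$, their $2t$ endpoints become the roots of pairwise disjoint branches that avoid $X$.
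\end{enumerate}
\end{fact}

\begin{proof}
For the first part, choose the edges one at a time. There is always a vertex at distance more than $g$ from $X$ and from the edges already chosen. It has degree $\Delta$, and we take any of its edges.

For the second part, let $ab$ be one of the edges. Every vertex within distance $h$ of $ab$ has degree $\Delta$. No such vertex lies on a short cycle, since otherwise $X$ would be within distance $h+g/2<g$ of $ab$.

Consider the non-backtracking walks of length at most $h$ that start at $a$ or $b$ and whose first step is not along $ab$. If two of them ended at the same vertex, then together with $ab$ they would contain a cycle of length at most $2h+1\le g$, which we have just excluded. So these walks form two disjoint branches, rooted at $a$ and $b$. The branches lie within distance $h$ of $ab$, and $2h<g$. Hence they avoid $X$ and the branches of the other edges.
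\end{proof}

The next lemma makes a nearly regular graph regular without creating short cycles.

\begin{lemma}\label{lem:complete}
Let $F$ be a simple graph on $[n]$ with maximum degree at most $\Delta$, no short cycle, and $\Delta n/2-t$ edges. Let $X$ contain its vertices of degree less than $\Delta$, and let $e_1,\dots,e_t$ be scattered with respect to $X$. Let $\varphi$ map the $2t$ endpoints of these edges to $X$ so that each $p\in X$ has exactly $\Delta-\deg_F(p)$ preimages. Form $F_\varphi$ by deleting $e_1,\dots,e_t$ and joining each of their endpoints $s$ to $\varphi(s)$. Then $F_\varphi$ is good.
\end{lemma}

We call $F_\varphi$ a \emph{completion} of $F$. By Fact~\ref{fact}, a completion exists whenever $4tB<n$.

\begin{proof}
The graph $F_\varphi$ is $\Delta$-regular. It is simple, because each endpoint $s$ gets exactly one new edge and has no neighbor in $X$ in the graph $F$.

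A short cycle would have to use a new edge, say from $\varphi(s)$ to $s$. Follow the cycle from $s$ until it next takes a new edge. This gives a path in $F-\{e_1,\dots,e_t\}$ from $s$ to $X$ or to another endpoint of a deleted edge. If the path ends in $X$ or at a different deleted edge, its length is at least $g$, because the edges are scattered. If it ends at the other endpoint of the deleted edge containing $s$, its length is at least $g$, because $F$ has no short cycle. In both cases the cycle is longer than $g$.
\end{proof}

\subsection{Graphs that differ in few edges.}

\begin{lemma}\label{lem:close}
Let $G$ and $G'$ be good graphs with $|E(G)\setminus E(G')|=t$, where $4tB<n$. Then at most $4t$ swaps transform $G$ into $G'$ through good graphs.
\end{lemma}

\begin{proof}
Let $F$ consist of the common edges of $G$ and $G'$, and let $X$ be its set of vertices of degree less than $\Delta$. Since $|X|\le2t$, Fact~\ref{fact} gives edges $e_j=a_jb_j$, for $j\in[t]$, that are scattered in $F$ with respect to $X$. We transform each of $G$ and $G'$ into a completion of $F$ that uses these edges, and then connect the two completions.

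\paragraph{From $G$ to a completion}
Let $p_jq_j$, for $j\in[t]$, be the edges of $G$ outside $F$. Obtain $G^{(j)}$ from $G$ by replacing $p_iq_i,a_ib_i$ with $p_ia_i,q_ib_i$ for all $i\le j$. The graph $G-\{p_1q_1,\dots,p_jq_j\}$ differs from $F$ only in edges inside $X$. So $e_1,\dots,e_j$ are scattered in it with respect to $X$, and $G^{(j)}$ is one of its completions. By Lemma~\ref{lem:complete}, $G^{(j)}$ is good.

In $G^{(j-1)}$, every path from $e_j$ to $X$ begins with a path in $F$ from $e_j$ to $X$ or to an earlier $e_i$. Hence $e_j$ and $p_jq_j$ are at distance at least $g$ in $G^{(j-1)}$. By Fact~\ref{fact}, applied with the empty vertex set, deleting these two edges leaves four disjoint branches at their endpoints. Thus the step from $G^{(j-1)}$ to $G^{(j)}$ is a swap, with $(x,u,y,v)=(p_j,q_j,b_j,a_j)$.

After $t$ swaps we reach a completion $F_\varphi$. In the same way, $t$ swaps lead from $G'$ to a completion $F_{\varphi'}$.

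\paragraph{Between two completions}
The maps $\varphi$ and $\varphi'$ take each value equally often. So at most $2t$ steps turn $\varphi$ into $\varphi'$, where a step exchanges the distinct values $x,y$ taken at two endpoints $u,v$. Every intermediate graph is a completion of $F$, and is therefore good. By Fact~\ref{fact}, $u$ and $v$ are the roots of disjoint branches of $F-\{e_1,\dots,e_t\}$ that avoid $X$ and all other endpoints. The new edges other than $xu$ and $yv$ do not touch these branches. Hence every step is a swap.
\end{proof}

\subsection{Arbitrary good graphs.}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:swaps}]
We first place $G_1$ on top of $G_0$ so that few short cycles appear. We then replace one graph by the other edge by edge, completing each intermediate graph.

\paragraph{Overlaying the graphs}
Rename the vertices of $G_1$ by a uniformly random permutation. Let $U$ be the multigraph formed by the edges of $G_0$, colored red, and the renamed edges of $G_1$, colored blue. Two parallel edges count as a short cycle.

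Every short cycle of $U$ uses both colors, so for some $j\ge1$ it consists of $j$ red and $j$ blue paths in alternation. There are fewer than $2^g$ possible sequences of path lengths. For each sequence, there are at most $n^{2j}\Delta^g$ ways to choose the red paths in $G_0$ and the blue paths in $G_1$. They close up into a cycle in the chosen order only if the renaming sends $2j$ specified distinct vertices to specified places. As $2j\le g$ and $g^2\le n$, this has probability at most
\[
\frac1{n(n-1)\cdots(n-2j+1)}\le\frac2{n^{2j}}.
\]
The expected number of short cycles is therefore at most $2\cdot2^g\Delta^g=2B$. Fix a renaming with at most $2B$ short cycles, and from now on let $G_1$ denote the renamed graph. Let $R$ be a set of at most $2B$ edges that meets all short cycles of $U$.

\paragraph{Replacing red edges by blue edges}
Give every vertex $\Delta$ ports. Assign its red edges to distinct ports, and do the same for its blue edges. Each color is now a perfect matching of the ports, so their union splits into alternating cycles.

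Process these cycles one after another. On a cycle with edges $f_1,f_1',\dots,f_m,f_m'$, where the $f_i$ are red, first delete $f_1$. Then, for $i=2,\dots,m$, delete $f_i$ and insert $f'_{i-1}$. Finally insert $f'_m$. This yields subgraphs $J_0=G_0,J_1,\dots,J_{\Delta n}=G_1$ of $U$ in which consecutive members differ in one edge. Each has maximum degree at most $\Delta$ and at least $\Delta n/2-2$ edges.

\paragraph{Completing the intermediate graphs}
The graph $J_j-R$ is simple, has no short cycle, and has $\Delta n/2-t_j$ edges for some $t_j\le2B+2$. Let $C_j$ be one of its completions. It is obtained by deleting $t_j$ edges and adding $2t_j$. Therefore
\[
|E(C_j)\setminus E(C_{j+1})|\le2t_j+1+t_{j+1}\le7B.
\]
The bound $7B$ also holds for the pairs $G_0,C_0$ and $G_1,C_{\Delta n}$. Since $28B^2<n$, all these completions exist, and Lemma~\ref{lem:close} applies to every consecutive pair in $G_0,C_0,\dots,C_{\Delta n},G_1$. The total number of swaps is at most $(\Delta n+2)\cdot28B\le n^3$.
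\end{proof}

\section{From a Single Swap to the 2-Cycle Problem.}\label{sec:reduction}

Let $M$ be the largest even integer not exceeding $n^{1-\gamma}/6$, and let $N=2M$. Note that $N\le n/(3B)$.

\begin{theorem}\label{thm:red}
Let $G$ be a simple $\Delta$-regular graph on $[n]$ with at most $\sqrt n$ short cycles, and let $G'$ be obtained from $G$ by a swap. Suppose that an algorithm $A$ with local memory $n^\delta$, $n^c$ machines, and $T$ rounds has advantage at least $n^{-c}$ on $G,G'$. Then the 2-cycle problem on $M$ vertices can be solved with error at most $1/M$ using
\begin{itemize}
\item $O\big((T+1)\log n/\log g\big)$ rounds,
\item local memory $O(n^\delta)$ and $n^{O(1)}$ machines.
\end{itemize}
Consequently, Conjecture~\ref{conj} implies $T+1=\Omega(\log g)$.
\end{theorem}

\begin{proof}
Let the swap replace $xu,yv$ by $xv,yu$. The graphs $G,G'$, and all choices below that depend only on them and on $A$, are built into the new algorithm. If $A$ uses shared randomness, we fix it to a value for which the advantage does not decrease. We write $\bit_b(a)$ for the $b$-th binary digit of $a$. The main step is the following lemma.

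\begin{lemma}\label{lem:embed}
Let $\pi_1,\dots,\pi_k$ be permutations of $[N]$, given as tables, and let $\pi=\pi_k\circ\dots\circ\pi_1$. For any $i\in[N]$ and any $b$, one can construct in $O(1)$ rounds a graph on $[n]$ that is isomorphic to $G$ if $\bit_b(\pi(i))=0$, and to $G'$ otherwise.
\end{lemma}

\begin{proof}
\paragraph{Choosing the branches}
Let $X$ consist of $x,y,u,v$ and one vertex from each short cycle of $G$. We have
\[
(|X|+2N)B\le(\sqrt n+4)n^{1/3}+2n/3<n,
\]
so Fact~\ref{fact} gives $N-1$ edges scattered with respect to $X$. Index them by $[N]\setminus\{i\}$. We call these edges, together with $xu$ and $yv$, the \emph{root edges}. Let $H$ be $G$ without the root edges.

In $H$ there is a branch at each endpoint of a scattered edge, and there are the two branches of the swap at $u$ and $v$. The latter lie within distance $h$ of $X$, and $2h<g$. So all $2N$ branches are disjoint, and none contains $x$ or $y$.

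Index the branches by $Z=[N]\times\{0,1\}$. Branches $(i,0)$ and $(i,1)$ are rooted at $u$ and $v$, respectively. For $a\ne i$, branches $(a,0)$ and $(a,1)$ are rooted at the ends of the $a$-th scattered edge. All branches are copies of one rooted tree $\mathcal T$. We write $\langle z,w\rangle$ for the copy of $w\in\mathcal T$ in branch $z$.

\paragraph{Rewiring the layers}
Define $h=2k+1$ permutations of $Z$ by
\begin{align*}
\rho_j(a,\epsilon)&=(\pi_j(a),\epsilon)&&\text{for }1\le j\le k,\\
\rho_{k+1}(a,\epsilon)&=(a,\epsilon\oplus\bit_b(a)),\\
\rho_{k+1+j}(a,\epsilon)&=(\pi_{k+1-j}^{-1}(a),\epsilon)&&\text{for }1\le j\le k.
\end{align*}
Their product $\rho=\rho_h\circ\dots\circ\rho_1$ satisfies
\begin{equation}\label{eq:rho}
\rho(a,\epsilon)=\big(a,\ \epsilon\oplus\bit_b(\pi(a))\big).
\end{equation}
Form $\widehat G$ from $G$ as follows. For every $z\in Z$ and every edge $ww'$ of $\mathcal T$, with $w$ at depth $j-1$ and $w'$ at depth $j$, replace the edge between $\langle z,w\rangle$ and $\langle z,w'\rangle$ by an edge between $\langle z,w\rangle$ and $\langle\rho_j(z),w'\rangle$. Keep all other edges, including the root edges. Each new edge depends on at most one entry of one permutation or of its inverse. Hence $\widehat G$ is built in $O(1)$ rounds by table lookups.

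\paragraph{The isomorphism}
For $w$ at depth $j$, let
\[
\psi\langle z,w\rangle=\langle\rho_h\circ\dots\circ\rho_{j+1}(z),\,w\rangle,
\]
and let $\psi$ fix the vertices outside the branches. This is a bijection that fixes all leaves. We follow its action on the three kinds of edges of $\widehat G$.
\begin{itemize}
\item The rewired edge between $\langle z,w\rangle$ and $\langle\rho_j(z),w'\rangle$ is sent to the copy of $ww'$ in branch $\rho_h\circ\dots\circ\rho_j(z)$. So the rewired edges are sent bijectively to the original tree edges.
\item An edge of $H$ that is not a tree edge meets the branches only at leaves. It is fixed.
\item The root of branch $z$ is sent to the root of branch $\rho(z)$. By \eqref{eq:rho}, the two ends of a scattered edge are either both fixed or exchanged, so that edge is sent to itself. The edges $xu,yv$ are fixed if $\bit_b(\pi(i))=0$, and are sent to $xv,yu$ otherwise.
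\end{itemize}
Thus $\psi(\widehat G)$ is $G$ in the first case and $G'$ in the second.
\end{proof}

\paragraph{Computing one bit of the product}
Let $\eta=n^{-c}$. In one \emph{trial}, we give every vertex of $\widehat G$ an independent random key of $\lceil(c+4)\log_2n\rceil$ bits and rename the vertices by the ranks of their keys. We then sort the edges and run $A$. The keys are distinct with probability at least $1-\eta/4$, and in that case the renaming is uniform. So the trial accepts with probability within $\eta/4$ of $\acc_A(G)$ or of $\acc_A(G')$, according to the value of $\bit_b(\pi(i))$.

We run $\lceil n/\eta^2\rceil$ independent trials in parallel and compare the fraction that accept with the midpoint of $\acc_A(G)$ and $\acc_A(G')$. The expected fraction is on the correct side of the midpoint, at distance at least $\eta/4$. By Hoeffding's inequality, we obtain the wrong bit with probability at most $e^{-n/8}$.

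\paragraph{Computing the whole product}
We do this for all $i\in[N]$ and all $O(\log N)$ digits in parallel. This computes the table of $\pi$ in $O(T+1)$ rounds on $n^{O(1)}$ machines, with error $e^{-\Omega(n)}$. Padding with identity permutations handles products of fewer than $k$ factors.

\paragraph{Solving the 2-cycle problem}
An instance on $M$ vertices has $2M=N$ oriented edges, which we number by sorting. Let $\sigma$ send an oriented edge $(a,a')$ to $(a',a'')$, where $a''$ is the neighbor of $a'$ other than $a$. The table of this permutation is computed in $O(1)$ rounds. Its orbits have length $M$ if there is one cycle, and length $M/2$ if there are two. So there are two cycles exactly when $\sigma^{M/2}$ is the identity.

Let $q=\lfloor k/2\rfloor\ge2$ and write $M/2$ in base $q$. For a digit $d<q$, the permutation $\sigma^{qe+d}=(\sigma^e)^q\sigma^d$ is a product of at most $k$ factors, each equal to $\sigma^e$ or $\sigma$. Horner's rule therefore computes $\sigma^{M/2}$ with $O(\log n/\log g)$ successive products. By a union bound, all of them are correct with probability at least $1-1/M$.

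\paragraph{Applying the conjecture}
Since $M=\Theta(n^{(2+\delta)/3})$, the algorithm uses $M^{O(1)}$ machines and local memory $O(M^{3\delta/(2+\delta)})$. The exponent $3\delta/(2+\delta)$ is less than $1$. Conjecture~\ref{conj} gives $(T+1)\log n/\log g=\Omega(\log M)$, that is, $T+1=\Omega(\log g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $g=\lfloor\gamma(r-2)/6\rfloor$. In a $\Delta$-regular graph of girth at least $r$, the non-backtracking walks of length $\lfloor(r-1)/2\rfloor$ from a vertex have distinct ends. Hence $n\ge(\Delta-1)^{(r-2)/2}$. As $2\Delta\le(\Delta-1)^3$, we obtain $(2\Delta)^g\le n^\gamma$. If $r_0$ is large enough, then $g\ge20$ and $n$ is as large as we have assumed. Both $G_0$ and $G_1$ are good, because $g<r$.

Suppose that a $T$-round algorithm has advantage at least $n^{-c}$ on $G_0,G_1$. By Theorem~\ref{thm:swaps} and the triangle inequality, it has advantage at least $n^{-c-3}$ on two good graphs that differ by one swap. Theorem~\ref{thm:red}, with $c+3$ in place of $c$, gives $T+1=\Omega(\log g)=\Omega(\log r)$. Hence $T>\kappa\log r$ for suitable $\kappa$ and $r_0$.
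\end{proof}

\section{Lower Bounds for Expanders and Random Graphs.}

In this section we assume Conjecture~\ref{conj}. Algorithms have local memory $n^\delta$ and polynomially many machines. Unless stated otherwise, they may err with probability $1/3$.

\subsection{Ramanujan graphs and lifts.}\label{sec:tools}

A \emph{2-lift} of a graph $Y$ has two copies of every vertex, and replaces every edge by one of the two perfect matchings between the copies of its ends. The choice is recorded by a sign on the edge. The eigenvalues of the lift are those of $Y$ together with those of the signed adjacency matrix \cite{BL}. A cycle of the lift projects to a closed non-backtracking walk in $Y$, so lifting does not decrease the girth. We use three published results.
\begin{itemize}
\item \emph{Lubotzky, Phillips, and Sarnak \cite{LPS}.} Let $p,q\equiv1\pmod4$ be primes such that $q>p^2$ and $p$ is a square modulo $q$. There is a connected $(p+1)$-regular graph $Y^{p,q}$ with $q(q^2-1)/2$ vertices and girth at least $2\log_pq$. All of its eigenvalues except the largest lie in $[-2\sqrt p,2\sqrt p]$.
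\item \emph{Marcus, Spielman, and Srivastava \cite{MSS}.} Every $\Delta$-regular graph has a signing whose signed adjacency matrix has no eigenvalue larger than $2\sqrt{\Delta-1}$.
\item \emph{Eigenvalue bounds \cite{BH}.} Let a $\Delta$-regular graph have smallest eigenvalue at least $-\theta$. Then every cut contains at most a fraction $\frac12+\frac\theta{2\Delta}$ of the edges, and every independent set contains at most a fraction $\frac\theta{\Delta+\theta}$ of the vertices.
\end{itemize}
For each $p$ there are infinitely many admissible $q$, for example all primes $q>p^2$ with $q\equiv1\pmod{4p}$. Every 2-lift of $Y^{p,q}$ has $n=q(q^2-1)$ vertices and girth at least $\frac23\log_pn$.

\subsection{One expander versus two.}

\begin{corollary}\label{cor:exp}
For infinitely many $n$, it takes $\Omega(\log\log n)$ rounds to distinguish a connected $6$-regular graph on $n$ vertices with spectral gap at least $1/4$ from a disjoint union of two such graphs on $n/2$ vertices each.
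\end{corollary}

\begin{proof}
Let $Y=Y^{5,q}$. Let $G_0$ be the lift consisting of two copies of $Y$, and let $G_1$ be the lift given by the signing of \cite{MSS}. The second largest eigenvalues of $Y$ and of $G_1$ are at most $2\sqrt5$. So both are connected and have gap at least $1-2\sqrt5/6>1/4$. The graphs $G_0$ and $G_1$ have girth $\Omega(\log n)$, and Theorem~\ref{thm:main} applies.
\end{proof}

With a larger prime $p$ in place of $5$, the same proof gives any constant gap below $1$ at constant degree.

\subsection{Testing and approximation.}

\begin{corollary}\label{cor:apx}
For all constants $\varepsilon>0$ and $\alpha\ge2$ there is a constant $\Delta$ such that, for infinitely many $n$, each of the following tasks takes $\Omega(\log\log n)$ rounds on $\Delta$-regular graphs:
\begin{enumerate}
\item distinguishing bipartite graphs from graphs in which every cut contains less than a fraction $\frac12+\varepsilon$ of the edges;
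\item approximating the minimum vertex cover within a factor $2-\varepsilon$, or the maximum independent set within a factor $\alpha$, even if only the size is required;
\item properly coloring a bipartite graph with at most $\alpha$ colors.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a prime $p\equiv1\pmod4$ larger than $16/\varepsilon^2$ and $16\alpha^2$, and let $\Delta=p+1$. Let $G_0$ consist of two copies of $Y^{p,q}$. Let $G_1$ be the lift in which all signs are negative, which is bipartite.

In $G_0$, every cut contains at most a fraction $\frac12+\frac1{\sqrt p}$ of the edges, and every independent set has at most $2n/\sqrt p$ vertices. Hence its vertex covers have more than $(2-\varepsilon)n/2$ vertices, its independent sets have fewer than $n/(2\alpha)$ vertices, and it has no proper coloring with at most $\alpha$ colors. In $G_1$, each side of the bipartition is both a vertex cover and an independent set, and has size $n/2$.

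The size of a set can be computed, and a coloring can be checked, in $O(1)$ rounds. So an algorithm for any of the tasks gives advantage at least $1/3$ on $G_0,G_1$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Components of random regular graphs.}

\begin{corollary}\label{cor:rand}
Fix $\Delta\ge3$ and let $n$ be divisible by $4$. Take the disjoint union of two independent uniformly random simple $\Delta$-regular graphs on $n/2$ vertices each, and permute the names of all vertices uniformly at random. Any algorithm that labels the connected components of this graph correctly with probability at least $1/2$ takes $\Omega(\log\log n)$ rounds.
\end{corollary}

\begin{proof}
Let $g=\lfloor\gamma\log n/\log(2\Delta)\rfloor$ and $n'=n/2$. We use two facts about fixed $\Delta\ge3$ from \cite{W}. A random $\Delta$-regular graph is $3$-connected with probability $1-o(1)$. Also, a uniformly random pairing of $\Delta n'$ ports gives a simple graph with probability $\Omega(1)$, and conditioned on this event the graph is uniform.

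For $\ell\le g$, the expected number of $\ell$-cycles in the pairing is at most
\[
\left(\frac{\Delta(\Delta-1)n'}{\Delta n'-2\ell}\right)^{\ell}\le\Delta^\ell.
\]
So our random graph has $O(\Delta^g)=O(n^{1/3})$ short cycles in expectation, and at most $\sqrt n$ of them with probability $1-o(1)$. By averaging, there is a graph $G$ with two $3$-connected components of size $n/2$ and at most $\sqrt n$ short cycles, such that the algorithm succeeds on a random renaming of $G$ with probability at least $1/3$.

Apply Fact~\ref{fact} to each component, with $X$ containing one vertex from each of its short cycles. This gives an edge $xu$ in the first component and an edge $yv$ in the second, such that replacing them by $xv,yu$ is a swap. The resulting graph $G'$ is connected.

Now run the algorithm, and accept if it outputs at least two different labels and the ends of every edge have the same label. This check takes $O(1)$ rounds. It accepts a random renaming of $G$ with probability at least $1/3$, and it never accepts $G'$. By Theorem~\ref{thm:red}, the algorithm takes $\Omega(\log g)=\Omega(\log\log n)$ rounds.
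\end{proof}

\end{document}
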